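# Tight Deterministic Approximation Schemes for Clustering in Doubling and Euclidean Spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give deterministic $(1+\varepsilon)$-approximation algorithms for $k$-Median, $k$-Means and Facility Location. For fixed $d$, they run in time $2^{O(\varepsilon^{-d})}n\log n$ in doubling dimension $d$, and in time $2^{O(\varepsilon^{-(d-1)})}n\log n$ in $\mathbb R^d$, $d\ge2$. For $k$-Median and $k$-Means, both exponents are optimal under Gap-ETH. The doubling lower bound is new. When every client may serve as a center and $d\ge 2$, we reduce the doubling exponent for these two problems to $\tilde O(\varepsilon^{-(d-1)})$.

## 1. Introduction

An instance consists of an $n$-point metric space $X=C\cup F$ of clients and candidate centers, opening costs $w_f\ge0$, and an integer $k$. We write $|xy|$ for distances and $|xS|=\min_{y\in S}|xy|$. For a fixed integer $z\ge1$, the *clustering problem* is to minimize
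$$\operatorname{cost}(S)=\sum_{f\in S}w_f+\sum_{x\in C}|xS|^z\qquad\text{over } S\subseteq F,\ |S|\le k .$$
This includes $k$-Median ($w=0$, $z=1$), $k$-Means ($w=0$, $z=2$) and Facility Location ($k=n$, $z=1$).

The space has doubling dimension at most $d$ if every ball is covered by $2^d$ balls of half the radius. The integer $d$ is given. We use a real RAM with roots and constant-time distance queries. The symbol $\kappa$ denotes quantities of the form $(2d)^{O(d)}$.

### Previous results

All of the following algorithms are randomized.

* Cohen-Addad, Feldmann and Saulpic [CFS] gave the first near-linear schemes in doubling metrics. Their time for $k$-Median is $2^{(1/\varepsilon)^{O(d^2)}}n\log^4n+2^{O(d)}n\log^9n$. For $k$-Means, $\log^4 n$ becomes $\log^5n$.
* Driemel, Höckendorff, Psarros, Sohler and Yue [DHPSY] obtained $2^{(d/\varepsilon)^{O(d)}}\tilde O(n)$ for $k$-Median and Facility Location, even when only one of $C,F$ is doubling.
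* Cohen-Addad, Karthik C. S., Saulpic and Schwiegelshohn [CKSS] obtained $2^{\tilde O(\varepsilon^{-(d-1)})}n\operatorname{polylog}n$ in $\mathbb R^d$. They proved a Gap-ETH lower bound of $2^{\Omega(\varepsilon^{-(d-1)})}$ for each $d\ge2$, and asked whether $2^{O(\varepsilon^{-(d-1)})}n^{O(1)}$ is achievable (their Question 1.1). For doubling metrics they note that their analysis gives $2^{\tilde O(\varepsilon^{-d})}$, which they describe as non-tight.

### New results

**Theorem 1.** In doubling dimension $d$, the clustering problem has a deterministic $(1+\varepsilon)$-approximation running in time $2^{\kappa\varepsilon^{-d}}\,n\log n$.

**Theorem 2.** Assume Gap-ETH. There is an absolute constant $c>0$ such that, for every $d\ge1$, neither $k$-Median nor $k$-Means in doubling dimension $d$ has an approximation scheme running in time $2^{(c/\varepsilon)^d}n^{O(1)}$.

**Theorem 3.** Fix $d\ge2$ and suppose $C\subseteq F$. Then $k$-Median and $k$-Means in doubling dimension $d$ have deterministic $(1+\varepsilon)$-approximations running in time $2^{O(\varepsilon^{-(d-1)}\log^{2d+2}(1/\varepsilon))}\,n\log n$.

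**Theorem 4.** For $X\subset\mathbb R^d$, $d\ge2$, the clustering problem has a deterministic $(1+\varepsilon)$-approximation running in time $2^{\kappa\varepsilon^{-(d-1)}}\,n\log n$.

Theorems 1 and 2 determine the dependence on $\varepsilon$ in the main theorem of [CFS] for every fixed $d$. Theorem 1 also removes the randomness and all but one factor of $\log n$. Theorem 3 improves the best known exponent by almost a factor $1/\varepsilon$ in the common setting where any input point can be a center. Theorem 4 answers the question of [CKSS]. We do not claim that $\kappa$ or Theorem 3 is optimal.

### Method and credit

We keep the "badly cut" idea of [CFS] and combine it with an average-case analysis, as in [CKSS]. The main new ingredients are three ways to compress the information that crosses the boundary of a part:

1. graded precision near thin boundaries (Section 5);
2. a prediction of the optimal centers from client density (Section 6);
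3. a second-order sparsification of Euclidean distance functions (Section 7).

Other borrowed ideas are credited where they are used. Throughout, $\varepsilon$ is sufficiently small, and it suffices to obtain ratio $1+O(\varepsilon)$.

## 2. Tools

In both settings we have the *packing bound*: a ball of radius $R\ge r$ contains at most $(4R/r)^d$ points with pairwise distances greater than $r$.

### Normalization

The algorithm of Gottlieb and Roditty [GR] deterministically builds a 2-spanner $G$ of $X$ with $2^{O(d)}n$ edges in time $2^{O(d)}n\log n$. Let $G_\tau$ consist of its edges of length at most $\tau$.

Find the least $\tau$ such that at most $k$ components of $G_\tau$ contain clients, and each of them contains a candidate with $w_f\le\tau^z$. This is a binary search over $0$, the edge lengths and the values $w_f^{1/z}$. Opening one such candidate per component costs at most $2n^{z+1}\tau^z$. The value $2\,\mathrm{OPT}^{1/z}$ passes the test. Hence
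$$(\tau/2)^z\le \mathrm{OPT}\le 2n^{z+1}\tau^z.$$
If $\tau=0$ we are done. Otherwise rescale so that $\tau=dn^{3z}/\varepsilon$, and forbid candidates with $w_f>2n^{z+1}\tau^z$.

Call the components of $G_{4n^2\tau}$ *islands*. They have diameter at most $4n^3\tau$, and an optimum serves every client inside its island. Delete islands without clients, and set distances between islands to $\infty$.

Finally, move each point to a point of a $20d$-net within distance $20d$. Keep client multiplicities and the cheapest candidate at each location. This changes each finite connection cost by $O(dn(4n^3\tau)^{z-1})=O(\varepsilon)\mathrm{OPT}$. We may therefore assume:

* distinct points are more than $20d$ apart;
* islands have diameter at most $2^H$, where $H=O(\log(dn/\varepsilon))$;
* $\mathrm{OPT}=\Omega(n/\varepsilon)$, and all finite costs are $2^{O(H)}$.

From now on, solutions meet every island, and pairs of points lie in a common island.

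Let $N_H\subseteq N_{H-1}\subseteq\cdots$ be nets: $N_i$ is maximal with pairwise distances greater than $2^i$. Thus $N_H$ has one point per island, and $N_i=X$ for $i\le0$. The standard top-down construction (see [KL]) takes $2^{O(d)}n$ time per level. It also lists the points of $N_i$ within $O(2^i)$ of each point. The same construction performs the move above.

Given a solution $L$, we can find for all $x$ a center $\ell(x)\in L$ with $|x\ell(x)|\le6|xL|$, in time $2^{O(d)}nH$. Each center marks a point of every $N_i$, $0\le i\le H$, within distance $2^i$. The point $x$ then uses the lowest level that has a mark within $2^{i+1}$ of it.

### A starting solution

The next lemma is in the spirit of Mettu and Plaxton [MP].

**Lemma 5.** A $2^{O(d)}$-approximation can be found deterministically in time $2^{O(d)}nH$.

*Proof.* Use the levels $i\in\{0,4,8,\dots\}$ up to $H$. The *value* of $p\in N_i$ is $2^{iz}$ times the number of clients within $2^i$ of $p$. Scan $N_i$ by decreasing value, using bucket sort. Keep $p$ unless a kept point of this level lies within $8\cdot2^i$. Give each kept $p$ the ball $B(p,2^{i+1})$.

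Consider the connected components of the hypergraph on $X$ formed by the balls of levels at most $i$. They have diameter at most $8\cdot2^i$. Indeed, by induction, earlier components have diameter at most $2^{i-1}$, so none of them meets two level-$i$ balls. Give each level-$i$ component the value of its level-$i$ kept point, or $0$ if it has none.

Let $\Psi(S)$ be the opening cost of $S$ plus the total value of the components, over all levels, that $S$ misses. If the component of $p\in N_i$ is missed, every client counted by $p$ has $|xS|>2^i$. Summing a geometric series gives $\Psi(S)\le2\cdot4^d\operatorname{cost}(S)$.

Conversely, if $|xS|>0$, choose $i$ with $17\cdot2^i<|xS|\le272\cdot2^i$. Charge $x$ to a point $p'\in N_i$ within $2^i$. Some kept $p$ within $8\cdot2^i$ of $p'$ has at least the value of $p'$, and its component is missed. Each $p$ is used by at most $32^d$ points $p'$. So $\operatorname{cost}(S)\le2^{O(d)}\Psi(S)$.

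It remains to minimize $\Psi$. Form a forest whose roots are the islands and whose inner nodes are the components, weighted by value. Its leaves are the candidates, with weights $-w_f$. Discard nodes with no candidate below them. We must choose at most $k$ leaves, at least one per tree, maximizing the weight of the union of their root paths.

Decompose the forest into paths by always continuing along the heaviest downward path to a leaf. Inner weights are nonnegative. So, by induction, the best $m\ge1$ leaves in a subtree collect exactly the weight of its $m$ heaviest paths. It is therefore optimal to take all root paths and then the heaviest remaining positive paths, up to $k$ in total. ∎

### Optimizing over a tree

**Lemma 6.** Consider a rooted tree with $N$ nodes, at most $n$ leaves and at most $K$ children per node. Each edge takes one of $\Lambda\ge2$ labels. Each node has a tabulated cost in $[0,\infty]$ that depends on the labels of its incident edges. The label at a leaf says whether the leaf is *open*. Suppose all finite total costs are at most $\Gamma$, where $\Gamma\ge n$.

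Among labelings with at most $k$ open leaves, one of cost at most $(1+\varepsilon)\mathrm{opt}+O(n)$ can be found in time $\Lambda^{O(K)}(N+\varepsilon^{-2}n\log\Gamma)$.

*Proof.* Contract chains of one-child nodes by min-plus matrix products. Binarize the tree, letting the new edges carry tuples of labels. The tree now has $O(n)$ nodes and maximum degree 3. Add 1 to every node cost.

We contract the tree in rounds, as in Frederickson's topology trees [F]. In a tree with $m\ge2$ nodes and maximum degree 3, fewer than $m/2$ nodes have degree 3. So at least $m/2$ edges have an endpoint of degree at most 2. Contract a maximal matching of these edges. This removes at least $m/10$ nodes and preserves the degree bound. After round $l$ there are $O(0.9^ln)$ clusters, each with at most three boundary edges.

Put $\eta_l=\varepsilon/(10(l+1)^2)$. A cluster formed in round $l$ has a table indexed by its boundary labels and by a budget $c$. The budget is a power of $1+\eta_l$ between $1$ and $O(\Gamma)$. Each entry is empty or points to a labeling of cost at most $c$. Tables of single nodes (round 0) are filled directly.

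To fill a later entry, try every label of the contracted edge and every split $(m\eta_lc,\,(1-m\eta_l)c)$ with integer $0\le m\le1/\eta_l$. In each half, take the entry with fewest open leaves among budgets not exceeding its share. Keep the best combination. With monotone scans, this takes $\Lambda^{O(K)}\eta_l^{-2}\log\Gamma$ time per cluster. The total is as claimed because $\sum_l0.9^l(l+1)^4$ converges.

Let $\alpha_l=\prod_{i\le l}\frac{1+\eta_i}{1-\eta_i}\le1+\varepsilon$. We claim that a labeling of cost $c^*$ is matched, at some budget at most $\alpha_lc^*$, by an entry with the same boundary labels and no more open leaves. Suppose its halves cost $c_1$ and $c_2$. Take the least budget $c$ with $(1-\eta_l)c\ge\alpha_{l-1}(c_1+c_2)$. Some split gives the halves at least $\alpha_{l-1}c_1$ and $\alpha_{l-1}c_2$, so the claim follows by induction. Output the entry of least budget with at most $k$ open leaves. ∎

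## 3. The framework

Let $\theta=2^{-h}$, where $h$ is a multiple of 4 to be chosen later.

A *hierarchy* is a sequence of at most $H+2$ nested partitions of $X$, from singletons at level 0 up to the islands. Each part has $2^{O(d)}$ children. Level-$i$ parts have diameter at most a specified number $D_i=O(\sqrt d\,2^i)$.

Let $P_i(x)$ be the level-$i$ part containing $x$. Let $j(x,y)$ be the highest level separating $x$ and $y$, with $j(x,x)=-\infty$. A pair $x\ne y$ is *torn* if $\theta2^{j(x,y)}\ge|xy|$.

A *token* $(q,\rho)$ is the assertion $|qS|\le\rho$. It *implies* $(q',\rho')$ if $\rho'\ge\rho+|qq'|$. A token set $A$ implies $A'$ if each token of $A'$ is implied by one of $A$. Define the 1-Lipschitz function
$$g_A(x)=\min_{(q,\rho)\in A}(|xq|+\rho).$$

A *scheme* with parameters $\beta\ge1$ and $\Lambda$ consists of a distribution on at most $\Lambda$ hierarchies, together with a family $\mathcal A_P\ni\emptyset$ for each part $P$. Each family has at most $\Lambda$ token sets, each of size at most $\Lambda$. Everything must be computable in time $\Lambda^{O(1)}nH$, and we require
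$$\Pr[j(x,y)\ge i]\le\beta\,(|xy|/2^i+\theta).\tag{P1}$$
In particular, a fixed pair is torn with probability at most $2\beta\theta$.

### Labelings

Given a solution $S$, call a part *occupied* if it meets $S$. A *labeling* for $S$ gives each occupied part two sets $\mathrm{Up}_P,\mathrm{Dn}_P\in\mathcal A_P$. Both are empty at the top level.

Let $\mathrm{In}_P=\{(y,0)\}$ if $P=\{y\}$ has level 0. Otherwise let $\mathrm{In}_P$ be the union of the Up sets of the occupied children of $P$. Put $W_P=\mathrm{In}_P\cup\mathrm{Dn}_P$. We require that

* $\mathrm{In}_P$ implies $\mathrm{Up}_P$, and
* $W_P$ implies $\mathrm{Dn}_{P'}$ for every occupied child $P'$.

If the lowest occupied part containing $x$ is $P$, at level $i^*$, define
$$\operatorname{est}(x)=\min\{D_{i^*},\,g_{W_P}(x)\}.$$
All tokens are true, by induction up the tree and then down. Hence $\operatorname{est}(x)\ge|xS|$. Also $\operatorname{est}=0$ on $S$.

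Fix a current solution $L$. For a client $x$, let $\hat x=\ell(x)$ if $(x,\ell(x))$ is torn, and $\hat x=x$ otherwise. The *value* of a labeling is
$$\sum_{f\in S}w_f+\sum_{x\in C}\big(|x\hat x|+\operatorname{est}(\hat x)\big)^z\ \ge\ \operatorname{cost}(S).$$

Minimizing the value is an instance of Lemma 6. The edge above $P$ carries either "unoccupied" or the pair $(\mathrm{Up}_P,\mathrm{Dn}_P)$, and all constraints are local. An occupied part pays for the clients with $\hat x$ in its unoccupied children. An open leaf pays its opening cost and for the clients with $\hat x$ at that leaf. The islands are joined by a dummy binary tree. The cost tables take $\Lambda^{2^{O(d)}}nH$ time to compute.

One *round* of our algorithm applies Lemma 6 to every hierarchy in the scheme. It replaces $L$ by the solution of least value found.

### The comparison solution

This solution is used only in the analysis. Let $S^*$ be optimal, and let $o(x)$ be the center of $S^*$ nearest to $x$. Put $a_x=|xo(x)|+|x\ell(x)|$. Then $\sum_{x\in C}a_x^z=O(\operatorname{cost}(L))$.

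Map each $o\in S^*$ to its nearest center $\pi(o)\in L$. For $\ell\in\pi(S^*)$, let $\sigma(\ell)$ be the point of $\pi^{-1}(\ell)$ nearest to $\ell$. Extend $\sigma$ to an injection from $L$ into $S^*$ padded with $k-|S^*|$ dummies.

The two *backups* of $\ell\in L$ are $\ell'=\pi(o(\ell))$ and $\sigma(\ell')$. Both lie within $3|\ell S^*|$ of $\ell$. None of these choices depends on the hierarchy. Let $L_{\rm bad}$ consist of the centers of $L$ that are torn from one of their backups, and set
$$S=\big(S^*\setminus\sigma(L_{\rm bad})\big)\cup L_{\rm bad}.$$
Then $|S|\le k$. For every $\ell'\in\pi(S^*)$, the set $S$ contains $\ell'$ or $\sigma(\ell')$. This has two consequences.

* **(S1)** Every client has $|xS|\le|xo(x)|+2|o(x)L|\le3a_x$.
* **(S2)** Every $\ell\in L$ has some $y\in S$, not torn from it, with $|\ell y|\le3|\ell S^*|$. Take $y=\ell$ if $\ell\in L_{\rm bad}$, and a backup otherwise.

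Call a client $x$ *lucky* if $o(x)\in S$ and neither $(x,\ell(x))$ nor $(x,o(x))$ is torn. Each $\ell$ lies in $L_{\rm bad}$ with probability at most $4\beta\theta$. Since $\sigma$ is injective, each client is unlucky with probability at most $8\beta\theta$.

**Proposition 7.** Suppose that, for every $L$, the comparison solutions have labelings satisfying
$$\operatorname{est}(x)\le\beta\big(|xy|+\theta2^{j(x,y)}\big)\quad\text{for all }x\in X,\ y\in S,\tag{P2}$$
$$\mathbb E\sum_{x\text{ lucky}}\big(\operatorname{est}(x)^z-|xo(x)|^z\big)\le\eta\operatorname{cost}(L).\tag{P3}$$
If $\eta+\beta^{z+1}\theta=O(\varepsilon)$, then a $(1+O(\varepsilon))$-approximation can be computed deterministically in time $\Lambda^{2^{O(d)}}\varepsilon^{-2}nH$.

*Proof.* Fix a client $x$, and apply (S2) to $\ell=\ell(x)$ to obtain $y$. Neither $(\hat x,\ell)$ nor $(\ell,y)$ is torn, and $j(\hat x,y)\le\max\{j(\hat x,\ell),j(\ell,y)\}$. Hence $\theta2^{j(\hat x,y)}\le3a_x$ and $|\hat xy|\le4a_x$. By (P2), the client contributes at most $(8\beta a_x)^z$ to the value.

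Use this bound for unlucky clients and (P3) for lucky ones. The expected extra opening cost is at most $4\beta\theta\operatorname{cost}(L)$. So the expected value is at most $\mathrm{OPT}+O(\varepsilon)\operatorname{cost}(L)$, and some hierarchy achieves this bound.

One round therefore returns cost at most $(1+O(\varepsilon))\mathrm{OPT}+O(\varepsilon)\operatorname{cost}(L)$. Starting from Lemma 5, $O(d)$ rounds suffice. ∎

For Theorems 1 and 4 we verify a stronger property.

**(E)** There are numbers $0\le E(x,y)\le\beta\theta2^{j(x,y)}$, depending only on the pair and the hierarchy, such that
$$\mathbb E\big[E(x,y)\,\mathbf 1_{(x,y)\text{ not torn}}\big]\le\beta\theta|xy|.$$
Moreover, every solution $S$ has a labeling with $\operatorname{est}(x)\le|xy|+E(x,y)$ for all $x\in X$ and $y\in S$.

Property (E) implies (P2). For a lucky client and $y=o(x)$ we have $E(x,y)\le\beta|xy|$. Its term in (P3) is therefore at most $z(2\beta|xy|)^{z-1}E(x,y)$. So (P3) holds with $\eta=O(\beta^z\theta)$.

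## 4. A small family of hierarchies for doubling metrics

We use ball carving with exponentially distributed radii, as in [ABN], with two changes. We discard radii that give thick boundaries, in the spirit of Christ's dyadic cubes [Chr]. We also compose carvings of different levels, so that all levels can share their randomness.

Let $b\in[4d,8d)$ be a power of two, and let $\delta=\theta^2\le1/(2b)$. Fix a level $0\le j\le H$ and put $R=2^j$. The *candidate radii* for $p\in N_j$ are $R(1+m\delta)$ for integers $0\le m<1/\delta$. Divide them into $b$ consecutive blocks of equal size, numbered $0,\dots,b-1$.

Each application specifies a score $Z(p,r)\ge0$. In every block, keep the half of the radii with the smallest scores. By Markov's inequality,
$$\text{every kept radius has score at most }2b\text{ times the mean over all candidates.}\tag{1}$$

Color each $N_j$ greedily with $24^d$ colors, so that points within $6R$ get different colors. Independently for each color, draw a block $l$ with probability $\gamma_l\propto2^{-l}$, and a uniform rank among the kept radii of a block. This determines a radius $r_p$ for every net point of that color, at every level. There are $2^{2^{O(d)}h}$ outcomes in total.

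Let $\phi_j(x)$ be the first $p\in N_j$, in a fixed order, with $|xp|\le r_p$. Define
$$\psi_j=\phi_j\circ\psi_{j-2h},\qquad \psi_j=\mathrm{id}\ \text{ for }j<0.$$
By induction, $|x\psi_j(x)|\le3\cdot2^j$. Two points share a level-$i$ part when $\psi_j$ agrees on them for all $j\ge i$. By the packing bound, this is a hierarchy with $D_i=6\cdot2^i$. Fix a point $c_P$ in each part $P$.

Say that $y$ is *within $r$ of a level-$j$ sphere* if $\big||py|-r_p\big|\le r$ for some $p\in N_j$.

**Lemma 8.**

(a) If $\psi_j$ is not constant on $B(y,a)$, then $y$ is within $a+3\delta2^j$ of a level-$j$ sphere.

(b) The probability that $B(y,a)$ is not contained in a level-$i$ part is $O(d)(a/2^i+\theta)$.

*Proof.* Put $r=a+3\delta R$. Say that $p$ *swallows* if $r_p>|py|+r$, and that it *straddles* if $\big||py|-r_p\big|\le r$. If $\psi_j$ is not constant on $B(y,a)$, then $\phi_j$ is not constant on $B(y,r)$. So some $p$ straddles and no earlier point swallows. This proves (a).

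We show that this event has probability at most $48br/R$. We may assume $2r<R/b$. Only the points $p$ within $3R$ of $y$ matter. There are at most $12^d\le2^b$ of them, and their radii are independent.

For one such $p$, at most $3r/(\delta R)$ candidates straddle. They lie in two consecutive blocks $l$ and $l+1$. Thus $p$ straddles with probability at most $6b\gamma_lr/R$. If block $l+2$ exists, then $p$ swallows with probability at least $\gamma_l/4$. Otherwise $\gamma_l\le4\cdot2^{-b}$. Hence
$$\Pr[p\text{ straddles}]\le\frac{24br}{R}\big(\Pr[p\text{ swallows}]+2^{-b}\big).$$
Multiply by the probability that no earlier point swallows, and sum over $p$. The events "$p$ is the first to swallow" are disjoint, so the sum is at most $48br/R$.

If $\psi_j$ is constant on a set, then so is $\psi_{j+2h}$. So (b) needs a union bound only over $i\le j<i+2h$. This gives $O(b)(a/2^i+h\theta^2)$, and $h\theta\le1$. ∎

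Thus (P1) holds with $\beta=O(d)$, whatever the score.

## 5. Proof of Theorem 1

We record a center more precisely the closer it lies to a sphere. Use the score
$$Z(p,r)=\sum_{q\in N_{j-h}\cap B(p,4R)}\max\Big\{\theta,\frac{\big||pq|-r\big|}{R}\Big\}^{-1/2}.$$
For fixed $q$ and $\mu\ge\theta$, at most a $3\mu$ fraction of the candidates lie within $\mu R$ of $|pq|$. So each summand has mean $O(1)$. By (1) and packing, for $\theta\le\mu\le2$,
$$\#\big\{q\in N_{j-h}:\big||pq|-r_p\big|\le\mu R\big\}\le2^{O(d)}\theta^{-d}\sqrt\mu.\tag{2}$$

**Tokens.** Let $y^{(s)}=y$ for $s\le0$. For $s>0$, let $y^{(s)}\in N_s$ be a fixed point within $2^s$ of $y^{(s-1)}$. Put $T_s(y)=(y^{(s)},2^{s+1})$. This token is implied by $(y,0)$ and implies $T_{s+1}(y)$. Its value $|xy^{(s)}|+2^{s+1}$ at $x$ is at most $|xy|+2^{s+2}$.

Let $t_j(y)$ be the largest $t\in\{1,\dots,h\}$ such that $y$ is within $2^{j-t}$ of a level-$j$ sphere. If there is none, let $t_j(y)=0$. Define
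$$s_j(y)=j-h-\Big\lfloor\frac{t_j(y)}{4d}\Big\rfloor,\qquad \bar s_i(y)=\min_{j\ge i}s_j(y).$$
For a level-$i$ part $P$, let $U_P$ consist of the tokens $T_s(y)$, with $y\in X$ and $\bar s_i(y)\le s\le i$, whose centers lie within $14\cdot2^i$ of $c_P$. Let $\mathcal A_P$ be the family of all subsets of $U_P$.

**Lemma 9.** $|U_P|\le2^{O(d)}\theta^{-d}$.

*Proof.* The packing bound handles all tokens with $s\ge i-h$. Let $s=i-h-m$ with $m\ge1$. Then some $j\ge i$ has $t_j(y)\ge4d\nu$, where $\nu=j-i+m$.

Fix $j$ and $m$. The point $y$ is within $2^{j-4d\nu}$ of one of $2^{O(d)}$ spheres. Choose $q\in N_{j-h}$ within $2^{j-h}$ of $y$. Since $4d\nu\le h$, the point $q$ is counted in (2) with $\mu=2^{1-4d\nu}$. So there are $2^{O(d)}\theta^{-d}2^{-2d\nu}$ choices of $q$.

By packing, each $q$ accounts for $2^{O(d)}2^{d\nu}$ tokens. Each $\nu$ arises from at most $\nu$ pairs $(j,m)$, and $\sum_\nu\nu2^{-d\nu}=O(1)$. ∎

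To compute the sets $U_P$, mark the eligible tokens at each level, and search the nets around each $c_P$. We obtain a scheme with $\Lambda=2^{2^{O(d)}\theta^{-d}}$.

**Property (E).** Given $S$, and a level-$i$ part $P$ below the top level, set
$$\mathrm{Up}_P=\{T_{\bar s_i(y)}(y):y\in S\cap P\}.$$
This is valid because $\bar s_i(y)$ is nondecreasing in $i$. Let $\mathrm{Dn}_P$ consist of all tokens of $U_P$ implied by the parent's set $W$.

For $x\ne y$, put $j=j(x,y)$ and $E(x,y)=2^{s_j(y)+2}\le4\theta2^j$. Let $y\in S$, so that $i^*\le j+1$. The token $T=T_{s_j(y)}(y)$ is implied by $W_{P_{j+1}(x)}$. Its value at $x$ is at most $V=|xy|+E(x,y)$.

If $V\ge D_{i^*}$, then $\operatorname{est}(x)\le V$ trivially. Otherwise, for every $i$ with $i^*\le i\le j$, we have $V<6\cdot2^i$. This gives $\bar s_i(y)\le s_j(y)\le i$ and $T\in U_{P_i(x)}$. So $T$ passes down to level $i^*$, and again $\operatorname{est}(x)\le V$.

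It remains to bound the expectation. Let $a=|xy|$, and suppose the pair is not torn, so $2^j<a/\theta$. If $2^j\le a$, then $E(x,y)\le4\theta a$. Otherwise note that $\psi_j(x)\ne\psi_j(y)$. By Lemma 8(a), $y$ is within $2a$ of a level-$j$ sphere. Hence $2^{-t_j(y)}\le4a/2^j$, and
$$E(x,y)=O\big(\theta2^j(a/2^j)^{1/(4d)}\big).$$
Each such $j$ occurs with probability $O(da/2^j)$. The expectation is therefore at most
$$4\theta a+O(d\theta a)\sum_{j:\,2^j>a}(a/2^j)^{1/(4d)}=O(d^2\theta a).$$
So (E) holds with $\beta=O(d^2)$. Proposition 7 with $\theta=\Theta(\varepsilon/\beta^{z+1})$ proves Theorem 1. ∎

## 6. Proof of Theorem 3

In this section $C\subseteq F$, $w=0$, $z\le2$ and $d\ge2$. Constants may depend on $d$. The set $S$ is the comparison solution. The idea is that the optimal centers lie at the densest net points, with few exceptions, so they have a short description.

### Describing the centers

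Let $\lambda>0$ be the largest decrease in cost obtainable by adding one center to $S^*$. Then *deleting any center of $S^*$ increases the cost by at least $\lambda$*. Otherwise we could delete it and add the best new center, which still gains at least $\lambda$, and so improve $S^*$.

A *cell* is a pair $Q=(q,u)$ with $q\in N_u$. Write $v=2^u$. Assign each client $x\notin S^*$ to one cell with $|xq|\le v$ and $12v<|xo(x)|\le24v$. Let $c_Q$ be the cost in $S^*$ of the clients assigned to $Q$. Opening one of them brings all of them within $2v$ of a center, so $c_Q\le2\lambda$.

Define the *budget*
$$Y_Q=\sum a_x^{z-1}\min\{a_x,v\},$$
summed over clients with $a_x>\theta v$ such that $x$ or $o(x)$ lies in $B(q,28v)$. Then $c_Q\le24Y_Q$.

At each scale, a client contributes to $O(1)$ cells. Its contributions at scales $v\le a_x$ form a geometric series, and it contributes at only $O(h)$ larger scales. Hence
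$$\sum_QY_Q=O(h)\operatorname{cost}(L).\tag{3}$$

For $s\le u$, order $N_s\cap B(q,27v)$ by decreasing number of clients within distance $2^s$. A *prefix* is an initial segment of this order. The algorithm knows this order.

**Lemma 10.** For every cell $Q$ and integer $0\le t\le h$, there is $\rho=2^s\in[2^{-t}v,v]$, independent of the hierarchy, with
$$c_Q\,\rho/v=O(2^{-t}Y_Q).$$
Moreover, for every hierarchy there is a set $A_{Q,t}\subseteq N_s\cap B(q,27v)$ such that:

1. each point of $A_{Q,t}$ is within $4\rho$ of $S$;
2. each $o\in S^*\cap S\cap B(q,25v)$ is within $2\rho$ of $A_{Q,t}$;
3. $A_{Q,t}$ differs from a prefix in $O(2^{td/2})$ points.

*Proof.* Put $r=2^{-t/2}v$. Let $\rho$ be the least power of two that is at least
$$\max\Big\{2^{-t}v,\ r\min\big\{1,(Y_Q/(2^t\lambda))^{1/z}\big\}\Big\}.$$
The bound on $c_Q\rho/v$ follows from $c_Q=O(Y_Q)$, from $c_Q=O(\lambda^{1/z}Y_Q^{1-1/z})$, and from $\frac12+\frac1z\ge1$.

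If $\rho\ge r$, the whole set $N_s\cap B(q,27v)$ has $O(2^{td/2})$ points. Take those within $\rho$ of $S$.

Otherwise $Y_Q\le2^t\lambda(\rho/r)^z$. Call a net point *heavy* if at least $M=\gamma\lambda/r^z$ clients lie within $\rho$ of it, where $\gamma>0$ is a small constant. The heavy points form a prefix. We modify it in two steps.

First delete the heavy points that are farther than $4\rho$ from $S$. By (S1), the clients within $\rho$ of such a point have $a_x>\rho$. Each of them contributes at least $\rho^z$ to $Y_Q$, and is near $O(1)$ net points. So we delete $O(Y_Q/(M\rho^z))=O(2^t)$ points.

Next consider $o\in S^*\cap S\cap B(q,25v)$. If a heavy point lies within $2\rho$ of $o$, it has survived. If none does, add a net point within $\rho$ of $o$. Properties 1 and 2 now hold, and we count the additions.

By packing, $O(2^{td/2})$ of these centers $o$ have no other center of $S^*$ within $r$. For any other such $o$, the cost of deleting it gives
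$$\lambda\le\sum_{x:\,o(x)=o}\big((|xo|+r)^z-|xo|^z\big).$$
No heavy point is within $2\rho$ of $o$, so only $O(M)$ clients are within $\rho$ of $o$. For small $\gamma$, their terms sum to at most $\lambda/2$.

If $|xo|>\rho$, the term is $r$ for $z=1$ and $2r|xo|+r^2$ for $z=2$. In both cases it is at most $3(r/\rho)^za_x^{z-1}\min\{a_x,v\}$. Thus the clients of $o$ contribute at least $\lambda(\rho/r)^z/6$ to $Y_Q$. There are at most $6\cdot2^t\le 6\cdot 2^{td/2}$ such centers. ∎

In particular, $s$ and $A_{Q,t}$ can be described with $O(h2^{td/2})$ bits.

### The scheme

Call a cell $(q,u)$ *$j$-active* if $j-h\le u\le j$ and $q$ is within $34\cdot2^u$ of a level-$j$ sphere. By Lemma 8(a), a cell in this range of scales is $j$-active whenever $\psi_j$ is not constant on $B(q,31\cdot2^u)$.

Use the hierarchy of Section 4 with the score
$$Z(p,r)=\sum_{u=j-h}^{j}2^{-(j-u)(d-1)}\,\#\big\{q\in N_u:\big||pq|-r\big|\le34\cdot2^u\big\}.$$
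At scale $u$ there are $O(2^{(j-u)d})$ relevant points $q$. Each is counted for an $O(2^{u-j})$ fraction of the candidates. So the mean score is $O(h)$. By (1), the number of $j$-active cells of scale $u$ in any ball of radius $O(2^j)$ is
$$O\big(h\,2^{(j-u)(d-1)}\big).\tag{4}$$

The token of a cell $(q,s)$ is $(q,13\cdot2^s)$. Its *core* is $B(q,4\cdot2^s)$. For $0\le j<H$, let $M_j$ consist of the following tokens:

* **(i)** the tokens of $j$-active cells whose cores meet $S$;
* **(ii)** for each $j$-active $Q=(q,u)$, with $t=u-j+h$ and $s$ from Lemma 10, the tokens of the cells $(q',s)$, $q'\in A_{Q,t}$, whose cores lie inside a single level-$(j+1)$ part.

All these tokens have $j-h\le s\le j$, and their cores meet $S$. Let $M_j(P)$ be those whose cores meet $S\cap P$. For an occupied part $P$ of level $i<H$, put
$$\mathrm{Up}_P=\{(c_P,12\cdot2^i)\}\cup\bigcup_{j\ge i}\{\text{tokens of }M_j(P)\text{ with }s\le i\},$$
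$$\mathrm{Dn}_P=\bigcup_{i\le j\le i+h,\ j<H}M_j\big(P_{j+1}(c_P)\big).$$

**Validity.** At level 0, the token $(y,0)$ implies the Up set. At higher levels, the tokens with $s<i$ already occur in a child's Up set. The token $(c_P,12\cdot2^i)$ and the tokens with $s=i$ are implied by the token $(c_{P'},6\cdot2^i)$ of a suitable child $P'$. In $\mathrm{Dn}_P$, the term $j=i$ lies in the parent's In set, and the other terms lie in the parent's Dn set.

Furthermore,
$$\operatorname{est}(x)\le|xq|+13\cdot2^s\quad\text{whenever }(q,13\cdot2^s)\in M_j(P_{j+1}(x)).\tag{5}$$
If $i^*\ge j-h$, the token lies in $W_{P_{i^*}(x)}$. Otherwise $D_{i^*}\le13\cdot2^s$.

**Number of labels.** Only the levels $i\le j\le i+h$ occur in the labels of $P$. For each such $j$ and each $j$-active cell $Q$ within $O(2^j)$ of $P$, record the description of $A_{Q,t}$. Also record two bits saying whether the token of $Q$ is in $\mathrm{Up}_P$ and in $\mathrm{Dn}_P$.

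This data determines both sets. Type (i) tokens have their own bits. A type (ii) token belongs to $M_j(P_{j+1}(c_P))$ exactly when its core lies in that part. Its membership in $M_j(P)$ is also determined when its core is inside $P$ or disjoint from $P$.

In the remaining case for $\mathrm{Up}_P$, we have $s\le i$, and the core is split at level $i$ but not at level $j+1$. Then some $\psi_{j'}$ with $i\le j'\le j$ is not constant on the core. Since $j'-h\le s\le j'$, the token belongs to a $j'$-active cell and has its own bit.

By (4) and $d/2\le d-1$, the number of bits is
$$O(h)\sum_{t=0}^hO\big(h2^{(h-t)(d-1)}\big)\cdot O\big(h2^{td/2}\big)=O\big(h^4\theta^{-(d-1)}\big).$$
Let $\mathcal A_P$ contain $\emptyset$ and all sets decoded from such data. Decoding needs only nearby net points, their client counts, and containment of cores in parts at most $h+1$ levels above them. All of this can be computed in time $\theta^{-O(1)}nH$. So $\log\Lambda=O(h^4\theta^{-(d-1)})$.

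### Accuracy

For (P2), let $y\in S\setminus\{x\}$ and $j=j(x,y)$, so $|xy|\le12\cdot2^j$. Take the least $s\ge j-h$ with $12\cdot2^s\ge|xy|$. Take $q\in N_s$ within $2^s$ of $y$. The cell $(q,s)$ is $j$-active, and its token is of type (i). By (5), $\operatorname{est}(x)=O(|xy|+\theta2^j)$.

For (P3), fix a cell $Q=(q,u)$ with assigned clients. Let $j$ be the highest level at which $B(q,31v)$ is split. This ball contains two points more than $12v$ apart, so $j\ge u$.

The event $j>u+h$ has probability $O(\theta)$. In that event, (P2) bounds the contribution of the lucky clients of $Q$ by $O(c_Q)$.

For $0\le t\le h$, the event $j=u+h-t$ has probability $O(2^t\theta)$. In that event, $Q$ is $j$-active. The cores of all points of $A_{Q,t}$ lie in $B(q,31v)$, which is inside one level-$(j+1)$ part. By Lemma 10 and (5), each lucky client of $Q$ has $\operatorname{est}(x)\le|xo(x)|+15\rho$. Their total excess is $O(c_Q\rho/v)=O(2^{-t}Y_Q)$.

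So the expected excess of $Q$ is $O(h\theta Y_Q)$. Lucky clients in $S^*$ have no excess. By (3), property (P3) holds with $\eta=O(h^2\theta)$. Proposition 7 with $\theta=\Theta(\varepsilon/\log^2(1/\varepsilon))$ proves Theorem 3. ∎

## 7. Proof of Theorem 4

Translate each island into $[0,2^H]^d$. Following Chan [Cha], shift the dyadic grid by $-(m2^H/M)(1,\dots,1)$. Here $M=1/\theta+1$ is odd, and $m$ is uniform in $\{0,\dots,M-1\}$.

The level-$i$ parts, for $0\le i\le H+1$, are given by the half-open grid cubes of side $2^i$. We take $D_i=\sqrt d\,2^i$. For $i\le H$, the shift modulo $2^i$ is uniform on the multiples of $2^i/M$. Therefore
$$\Pr[\text{a level-}i\text{ grid hyperplane meets a fixed segment of length }u]\le d\,(u/2^i+\theta).\tag{6}$$
This gives (P1).

A grid cube of any dyadic side $\omega$, with center $q$, defines the token $(q,\sqrt d\,\omega)$. We regard $(y,0)$ as a cube of side 0. A cube's token implies the token of any grid cube containing it. Passing to a containing cube of side $\omega$ increases the value $|xq|+\rho$ by at most $2\sqrt d\,\omega$. Put $e_i=\theta2^i$.

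The proof of the next lemma adapts an idea from Dudley's approximation of convex bodies [Du].

**Lemma 11.** Each grid cube $P$ of level $i\le H$ has an explicit family $\mathcal A_P$ of $2^{\kappa\theta^{1-d}}$ token sets, each of size at most $\kappa\theta^{1-d}$, with the following property. Every finite set $A$ of cube tokens implies some $A'\in\mathcal A_P$ such that, for all $p\in\partial P$ and all $V$ with $g_A(p)\le V\le2D_i$,
$$g_{A'}(p)\le V+15d\,e_i\min\{1,\sqrt{e_i/V}\}.$$

*Proof.* For $0\le t\le h/4$, put $v_t=2\sqrt d\,16^te_i$ and $s_t=2^te_i$. Note that $v_{h/4}=2D_i$. Obtain $A_t$ from $A$ by enlarging every cube of side less than $4^{-t}e_i$ to that side.

*Construction.* Fix $t$, a dyadic side $\omega\in[4^{-t}e_i,\,2\cdot16^te_i]$, and a facet $\Phi$ of $P$. Let $Z$ be the set of centers of the side-$\omega$ cubes of $A_t$ that lie within $2v_t$ of $\Phi$. Write $\bar q$ for the projection of $q$ to the hyperplane of $\Phi$.

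Consider all pairs $(p,q)$ where $p\in\Phi$ and $q$ is a nearest point of $Z$ to $p$. Bucket these pairs by the position of $p+\bar q$, using a $(d-1)$-dimensional grid with cells of diameter $s_t$. From each nonempty bucket choose one pair, and put its cube in $A'$. Do this for all $t,\omega,\Phi$.

*Counting.* The points $p+\bar q$ lie in a $(d-1)$-dimensional cube of side $O(\sqrt d\,2^i)$. Since $d\ge2$, there are at most $m_t=\kappa\theta^{1-d}2^{-t}$ buckets. At most $m_t2^{O(d(t+1))}$ grid cubes of side $\omega$ have their center within $2v_t$ of $\Phi$.

Let $\mathcal A_P$ allow any choice of at most $m_t$ of these cubes for each $(t,\omega,\Phi)$. There are $O(d(t+1))$ pairs $(\omega,\Phi)$ for each $t$. Hence
$$\log|\mathcal A_P|\le\sum_tO\big(d^2(t+1)^2\big)m_t=\kappa\theta^{1-d}.$$

*Error.* Given $p\in\Phi$ and $V$, take the least $t$ with $V\le v_t$. Some token of $A_t$ has a side $\omega$ in the stated range and has value at $p$ at most
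$$V'=V+2\sqrt d\,4^{-t}e_i\le2v_t.$$
Put $\rho=\sqrt d\,\omega$. The nearest point $q\in Z$ to $p$ satisfies $|pq|\le V'-\rho$. Let $(p',q')$ be the pair chosen from the bucket of $(p,q)$. Because $q$ and $q'$ are nearest points,
$$0\le|pq'|^2-|pq|^2\le\big(|pq'|^2-|pq|^2\big)+\big(|p'q|^2-|p'q'|^2\big)=2\langle p-p',\bar q-\bar q'\rangle.$$
Also $\|(p-p')+(\bar q-\bar q')\|\le s_t$. Expanding the square gives
$$|pq'|^2-|pq|^2\le s_t^2\qquad\text{and}\qquad\|\bar q-\bar q'\|\le s_t.$$

We claim that $|pq'|+\rho\le V'+8\cdot4^{-t}e_i$. There are three cases.

* If $t\le1$, the excess over $V'$ is at most $s_t\le8\cdot4^{-t}e_i$.
* If $\omega>s_t$, then $\bar q=\bar q'$, because the centers lie on a lattice of spacing $\omega$. So $|pq'|=|pq|$.
* Otherwise $V>v_{t-1}\ge2\sqrt d\,s_t\ge2\rho$. The excess is at most $s_t^2/(2(V'-\rho))\le s_t^2/v_{t-1}\le8\cdot4^{-t}e_i$.

Thus $g_{A'}(p)\le V+10\sqrt d\,4^{-t}e_i$. Finally, $V\le v_t$ gives $4^{-t}\le\min\{1,(2\sqrt d\,e_i/V)^{1/2}\}$. ∎

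Given $S$, obtain $\mathrm{Up}_P$ by applying Lemma 11 to $\mathrm{In}_P$. Obtain $\mathrm{Dn}_P$ by applying it to the parent's set $W$. We verify (E), assuming $15d\theta\le1$.

Let $x\ne y$, $a=|xy|$ and $j=j(x,y)$. Walk along the segment from $y$ to $x$. It leaves the cubes $P_0(y),\dots,P_j(y)$ at boundary points $p_0,\dots,p_j$. It then enters $P_j(x),\dots,P_0(x)$ at boundary points $p'_j,\dots,p'_0$, in this order. Put $u_i=|yp_i|\le|yp_i'|$, and define
$$\xi_i=15d\,e_i\min\{1,\sqrt{e_i/u_i}\},\qquad E(x,y)=2\sum_{i=0}^j\xi_i\le60d\,\theta2^j.$$

Suppose $y\in S$. By the Lipschitz property, Lemma 11 and induction,
$$g_{\mathrm{Up}_{P_i(y)}}(p_i)\le u_i+\xi_0+\dots+\xi_i.$$
Here the lemma is applied with $V=u_i+\xi_0+\dots+\xi_{i-1}$, which lies in $[u_i,2D_i]$.

If $a+E(x,y)\ge D_{i^*}$, then $\operatorname{est}(x)\le a+E(x,y)$ trivially. Otherwise continue the induction through the Dn sets at $p'_j,\dots,p'_{i^*}$. At $p'_i$, take $V$ to be $|yp'_i|$ plus the error accumulated so far. Then $u_i\le V\le a+E(x,y)<D_i$, so this step adds at most $\xi_i$. Moving on to $x$ gives $\operatorname{est}(x)\le a+E(x,y)$.

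It remains to bound the expectation. If the pair is not torn, only levels with $e_i<a$ occur. For $u\ge e_i$, inequality (6) gives $\Pr[j\ge i,\ u_i\le u]\le2du/2^i$. Since $u_i\le a$, summing over $u=2^me_i\le2a$ yields
$$\mathbb E[\xi_i\mathbf 1_{j\ge i}]\le O(d\,e_i)\sum_m d\theta\,2^m\,2^{-m/2}=O\big(d^2\theta\sqrt{ae_i}\big).$$
The sum over levels with $e_i<a$ is geometric and equals $O(d^2\theta a)$. So (E) holds with $\beta=O(d^2)$. Proposition 7 with $\theta=\Theta(\varepsilon/\beta^{z+1})$ proves Theorem 4. ∎

## 8. Proof of Theorem 2

We use Gap-ETH [Di, MR] in its bounded-occurrence form, which follows from the linear-size reduction of [PY]. It gives constants $\xi,\gamma_0>0$ and $D$ with the following property. For 3-CNF formulas with $\nu$ variables, each occurring at most $D$ times, no algorithm running in time $2^{\xi\nu}\nu^{O(1)}$ distinguishes satisfiable formulas from those in which every assignment violates at least $\gamma_0\nu$ clauses. The randomized hypothesis gives the theorem for randomized algorithms.

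We go through a covering problem, as in [GK].

**The covering instance.** The candidates are the $2\nu$ literals, and $k=\nu$. There is one client for each clause, *covered* by its literals. There is one client for each variable, covered by its two literals. A satisfying assignment covers all clients.

Suppose at most $\nu$ literals leave $U$ clients uncovered. At most $U$ variables have no chosen literal, so at most $U$ variables have both. An assignment that agrees with the choice on the other variables violates at most $(D+1)U$ clauses. In the negative case, therefore, $U\ge\gamma|C|$, where $\gamma=\gamma_0/(D+1)^2$.

**The metric.** Let $N=(D+1)\nu\ge\max\{|C|,|F|\}$, and let $t$ be least with $2^{dt}\ge N$. Name the clients by distinct strings of length $t$ over an alphabet of size $2^d$. Do the same for the candidates.

* Two points on the same side are at distance $2^{-i}$, where $i\ge1$ is the first position at which their names differ.
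* A client and a candidate are at distance $1$ if the candidate covers the client, and at distance $1+2^{-t}$ otherwise.

Each side is an ultrametric with nonzero distances in $[2^{-t},1/2]$. Cross distances are at least 1 and differ by at most $2^{-t}$. So the triangle inequality holds.

A ball of radius $R\ge1$ is covered by two balls of radius $1/2$, one for each side. A ball of radius $R<1$ lies in one side. If it is not a single point, it has diameter $2^{-i}\le R$ for some $i$. Splitting it by the $i$-th symbol gives at most $2^d$ sets of diameter at most $R/2$. Thus the doubling dimension is at most $d$.

**The gap.** A satisfiable formula gives cost $|C|$. In the negative case, every solution costs at least $(1+\gamma2^{-t})|C|$, for every $z\ge1$. A $(1+\varepsilon)$-approximation with $\varepsilon=\gamma2^{-t-1}$ distinguishes the two cases. Since $2^{dt}\le2^dN$, for $c\le\gamma/4$ we have
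$$(c/\varepsilon)^d\le(4c/\gamma)^dN\le4c(D+1)\nu/\gamma.$$
For a sufficiently small absolute constant $c$, this is at most $\xi\nu$, contradicting Gap-ETH. ∎
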